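# The $n$-vicinities state equation to all orders, uniformly through the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $n$-vicinities method approximates the state equation of an Ising ferromagnet using two cumulants of the energy. We keep $n$ cumulants and prove an error bound in terms of the effective coordination number $\gamma$. Once centred at the critical temperature, the resulting equation gives the magnetization with *relative* error $O(\gamma^{-(n+1)/2})$. This holds in every field and arbitrarily close to the critical point, on both sides of it. The critical amplitudes and the jump of the specific heat are therefore determined to all orders. The result covers hypercubic lattices of arbitrary anisotropy and three-dimensional lattices with slowly decaying couplings, provided $\gamma$ is large.

## 1. Introduction

Kryzhanovsky and Litinskii [1], [2] sort the spin configurations into $n$-vicinities, that is, sets of fixed magnetization $m$, and treat the energy in each set as Gaussian. They obtain a closed state equation and the critical value $b_c=(1-\sqrt{1-4/\gamma})/2$. Later papers add higher moments [3] and long-range couplings [4]. The accuracy is assessed by comparison with simulations and exact solutions.

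Adding cumulants produces the expansion of Plefka [5] and of Georges and Yedidia [6]. Its critical point is the series of Fisher and Gaunt [7], which Butera and Pernici [8] carried to twelfth order. These calculations are formal. Among rigorous results, the leading mean-field term is known with an additive error [9]. Above four dimensions the susceptibility and the magnetization have classical exponents [10], [11]. The susceptibility amplitude on the disordered side exists [12], and it is known to leading order for spread-out couplings [13].

An additive error, however small, does not determine the shape of the transition, because both sides of the state equation vanish at the critical point. Here we prove a bound that vanishes there too, for every order of the expansion. Section 3 gives the additive estimate. The main work is in section 4, which treats the critical region, including its ordered side.

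We use Callen's identity [14], the backbone expansion [10], [11], and a finite-difference inequality of the kind used in [13]. Truncating the memory of a walk is an idea from the lace expansion [15].

## 2. Basic Expressions

Let the connection matrix on $\mathbf Z^D$ be of one of two kinds:

(a) nearest-neighbour bonds with arbitrary strengths $J_1,\dots,J_D\ge0$, in any dimension;

(b) $T_{xy}=|x-y|_1^{-D-\alpha}$ for $x\ne y$, with $D$ fixed (for example $D=3$) and $0<\alpha\le1$.

Put
$$P(x)=\frac{T_{0x}}{\sum_yT_{0y}},\qquad \gamma=\frac1{\sum_xP(x)^2},\qquad \eta=\gamma^{-1/2},$$
so that $P\le\eta$. In the isotropic case (a), $\gamma=2D$. In case (b), $\gamma$ is of order $\alpha^{-2}$. The Gibbs weight is
$$\exp\Big(\lambda\sum_{\{x,y\}}P(x-y)s_xs_y+h\sum_xs_x\Big),$$
where $\lambda=\gamma b$ in the notation of [1] and $h=\beta H$. A *state* is a pair $(\lambda,h)$ with $h>0$, and $h=0$ means the limit $h\downarrow0$. Write $m=\langle s_0\rangle$ and $E=\sum_yP(y)\langle s_0s_y\rangle$. Let $\lambda_c$ be the critical point and $E_c$ the zero-field limit of $E$ as $\lambda\uparrow\lambda_c$.

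Let $f(m,\lambda)$ be the Legendre transform in $h$ of $N^{-1}\ln Z_N$ in the infinite-volume limit. It is the free energy of the vicinity with magnetization $m$. Let $f_n$ be its Taylor polynomial of order $n$ in $\lambda$. The function of [1] is
$$f_2=\tfrac{1+m}2\ln\tfrac{1+m}2+\tfrac{1-m}2\ln\tfrac{1-m}2-\frac\lambda2m^2-\frac{\lambda^2}{4\gamma}(1-m^2)^2 .$$
Define
$$U_n(m^2,\lambda)=m^{-1}\partial_mf_n,\qquad E_n(m^2,\lambda)=-2\partial_\lambda f_n,\qquad \varepsilon=m^2+|\lambda-\lambda_c|.$$

**Theorem.** *Fix $n\ge1$ and $\Lambda\ge2$, and put $\delta=\gamma^{-(n+1)/2}$. There are $K$ and $\gamma_0$ such that, whenever $\gamma\ge\gamma_0$, $0\le\lambda\le\Lambda$, $h\ge0$ and $m>0$,*
$$|U_n(0,\lambda_c)|\le K\delta,\tag{1}$$
$$\big|h/m-U_n(m^2,\lambda)+U_n(0,\lambda_c)\big|\le K\delta\varepsilon,\tag{2}$$
$$\big|E-E_c-E_n(m^2,\lambda)+E_n(0,\lambda_c)\big|\le K\delta\varepsilon.\tag{3}$$
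*The equation $h=m_n[U_n(m_n^2,\lambda)-U_n(0,\lambda_c)]$ has a unique root $m_n\in(0,1)$, and*
$$|m/m_n-1|\le K\delta.\tag{4}$$
*In the isotropic case (a) one may take $\delta=\gamma^{-\lceil(n+1)/2\rceil}$.*

Below, $\gamma$ is always sufficiently large. Constants may depend on $\Lambda$, on the fixed integers, and on $D$ in case (b). They depend on nothing else.

**Fourier integrals.** For fixed $i,j\ge0$, with normalized measure on the Brillouin zone,
$$\int|\hat P|^i(1-\hat P)^{-j}\le K\eta^i.\tag{5}$$

In case (a), $\hat P=\sum_aw_a\cos k_a$ with $\sum w_a=1$ and $\sum w_a^2=2\eta^2$. Khintchine's inequality gives $\int\hat P^{2i}\le K\eta^{2i}$. Also $1-\hat P\ge\prod_a(1-\cos k_a)^{w_a}$. When all $2jw_a\le1/4$, Jensen's inequality gives
$$\int(1-\hat P)^{-2j}\le\Big(\int(1-\cos k_1)^{-1/4}\Big)^{8j}.$$
The Cauchy–Schwarz inequality now yields (5).

In case (b), split the Fourier sum at $|x|_1=1/|\mathbf k|_\infty$. The inner part is at most $K\alpha\ln(2\pi/|\mathbf k|_\infty)$. The outer part has mass at least $c|\mathbf k|_\infty^\alpha$, while summation by parts bounds its Fourier sum by $K\alpha|\mathbf k|_\infty^\alpha$. Thus $|\hat P|\le K\alpha\ln(2\pi/|\mathbf k|_\infty)$ and $1-\hat P\ge c|\mathbf k|_\infty^\alpha$ for small $\alpha$, which gives (5).

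**Correlation inequalities.** Let $C(x,y)=\mathrm{Cov}(s_x,s_y)$. For $\lambda\le\lambda_c$ let $G^\lambda$ be the zero-field pair correlation and $\chi=\sum_xG^\lambda(x)$. Put $G=G^{\lambda_c}$. We use the following standard facts [16], [17].

- Spin correlations increase with couplings and fields (Griffiths).
- $C$ decreases with the fields, and $\mathrm{Cov}(s_x,s_zs_y)\le\langle s_z\rangle C(x,y)+\langle s_y\rangle C(x,z)$ (GHS).
- In zero field the fourth cumulant is nonpositive (Lebowitz). Its modulus is at most $2\sum_z\prod_{a=1}^4G^\lambda(x_a-z)$ [10].
- For bounded functions of boundedly many spins, $|\mathrm{Cov}(F,F')|\le K\sum C(x,y)$, summed over the two supports [18].

Both families are reflection positive [9], [19]. Hence, for summable $u$,
$$\Big\langle e^{\sum_xs_x((1-P)u)_x}\Big\rangle\le e^{(u,(1-P)u)/2\lambda},\qquad 0\le\hat C\le\frac1{\lambda(1-\hat P)},\tag{6}$$
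and $1\le\lambda_c\le\int(1-\hat P)^{-1}=1+O(\eta^2)$.

Let $I$ be the Kronecker delta. The symbol $\Psi$ denotes a function $K(I+P)^{*j}*G^{*j}$, where $K$ and $j$ may increase from line to line. By (5), (6), and $C\le G$ for $\lambda\le\lambda_c$,
$$\sup_x(P^{*i}*\Psi)(x)\le K\eta^i,\qquad \sup_x(P^{*i}*C)(x)\le K\eta^i.\tag{7}$$
The two bounds on the fourth cumulant give $\chi^2[1-(G*P*G)(0)]\le\partial_\lambda\chi\le\chi^2$. Since $\chi$ diverges at $\lambda_c$, we obtain the first of the following inequalities. The second is proved in [20].
$$1\le(\lambda_c-\lambda)\chi\le2\quad(\lambda<\lambda_c),\qquad m^2\ge1-\lambda_c^2/\lambda^2\quad(\lambda>\lambda_c).\tag{8}$$

**Size of the cumulants.** For $j\ge2$, the coefficient of $\lambda^j$ in $f$ is a finite sum over connected multigraphs with $j$ edges [5], [6]. Each term is a polynomial in $m^2$ times a lattice sum of products of $P$.

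Graphs with a bridge do not occur. Indeed, at fixed local magnetizations, the derivative of the free energy in a coupling $xy$ that joins two otherwise independent systems is exactly $-m_xm_y$. In the Fourier integral for a bridgeless graph, the wave vector of each edge is uniformly distributed. Hölder's inequality bounds the lattice sum by $\int|\hat P|^j$. Therefore
$$f_j-f_{j-1}\text{ is a polynomial with coefficients }O(\eta^j),\qquad j\ge2.\tag{9}$$
In the isotropic case the lattice sums are polynomials in $1/\gamma$, so the bound improves to $O(\gamma^{-\lceil j/2\rceil})$.

## 3. Analysis of the state equation with an additive error

**Proposition 1.** *For integers $n>p\ge1$ and all states with $\lambda\le\Lambda$,*
$$|h-mU_n|+|E-E_n|\le K\eta^p.$$

**The local field.** Put
$$\xi_x=s_x-m,\qquad \phi_x=\sum_yP(x-y)\xi_y,\qquad \zeta=h+\lambda m-\operatorname{artanh}m.$$
If $F$ does not depend on $s_x$, Callen's identity reads
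$$\langle\xi_xF\rangle=(1-m^2)\langle\Phi(\zeta+\lambda\phi_x)F\rangle,\qquad \Phi(u)=\frac{\tanh u}{1+m\tanh u}.\tag{10}$$

Apply (6) to multiples of $u=P+\dots+P^{*(i-1)}$ and let $i\to\infty$. Since $P^{*i}*\xi\to0$ in mean square, $\phi_x$ is sub-Gaussian with variance parameter $4\lambda^{-1}\int\hat P^2/(1-\hat P)$. Thus $\lambda\phi_x$ is $O(\eta)$ in every fixed $L^q$ norm.

Taking $F=1$ in (10) gives $|\zeta|\le2\Lambda$. As $\Phi'\ge c$ on bounded intervals, it then gives $\zeta=O(\eta)$. The Taylor coefficients of $\Phi$ are polynomials in $m$, and $\Phi(u)=u+O(u^2)$.

**Polynomial approximation.** Say that a quantity has *class $j$* if it differs by $O(\eta^j)$ from a polynomial in $m,\lambda$ with bounded degree and bounded coefficients. The polynomial may depend on the lattice and on the sites involved. Class $j$ is preserved by sums, products and averages. Write $X\equiv Y$ if $X-Y$ is $\eta$ times a quantity of class $j$.

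We prove by induction that $\zeta$ and all moments $\langle\xi_{x_1}\cdots\xi_{x_r}\rangle$ have every class, uniformly in the sites for each fixed $r$. Class 0 is trivial. Assume class $j$.

Let $F$ be a monomial in the $\xi$'s not containing $\xi_x$. Taylor expansion of (10) gives
$$\langle\xi_xF\rangle=\sum_{a=0}^jc_a\,\mathbf E\langle\xi_{y_1}\cdots\xi_{y_a}F\rangle+O(\eta^{j+1}).\tag{11}$$
Here the $c_a$ have class $j$, and $\mathbf E$ averages over "children" $y_i$ obtained from $x$ by independent $P$-steps.

Apply (11) to each child in turn, and continue for $j+1$ generations. A replacement is legitimate unless the site being replaced occurs in another factor. That event has probability $O(\eta)$ and is determined before the children of the site are chosen. Its contribution, both before and after replacement, is therefore $\equiv0$. We obtain
$$\langle\xi_xF\rangle\equiv\mathbf E\langle QF\rangle,$$
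where $Q$ is a bounded polynomial in boundedly many spins of generation $j+1$. The rule defining $Q$ does not depend on $F$.

The covariance bound and (7) give $\mathbf E\,\mathrm{Cov}(Q,F)=O(\eta^{j+1})$. The choice $F=1$ gives $\mathbf E\langle Q\rangle\equiv0$. Hence $\langle\xi_xF\rangle\equiv0$, so moments at distinct sites have class $j+1$. Repeated sites are removed using $\xi^2=1-m^2-2m\xi$.

In particular $\langle\phi_x^a\rangle\equiv0$ for $a\ge1$. Expanding $\langle\Phi(\zeta+\lambda\phi_x)\rangle=0$ now expresses $\zeta$, modulo $\equiv$, through powers $\zeta^a$ with $a\ge2$. These have class $j+1$, because $\zeta$ has class $j$ and is $O(\eta)$. The induction is complete.

**Identification of the polynomial.** The high-temperature expansion converges for complex $|\lambda|,|h|$ smaller than an absolute constant [17]. Thus $h$ and $E$ are bounded analytic functions of $(m,\lambda)$ in a fixed neighbourhood of the origin.

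Let $Q$ now denote a polynomial approximating $\zeta$ within $K\eta^{p+1}$, and let $d\ge n$ bound its degree. Consider $0<m\le r_0$ and $0\le\lambda\le\eta^{1/d}$, with $r_0$ a small absolute constant. There the Taylor remainder of $h$ after order $(p+1)d$ in $\lambda$ is $O(\eta^{p+1})$. By (9), so are the terms between that order and order $n$.

Consequently the polynomial $Q-(mU_n+\lambda m-\operatorname{artanh}m)$ is $O(\eta^{p+1})$ on this rectangle. Its degree in $\lambda$ is at most $d$, so its coefficients are $O(\eta^p)$. The same argument applies to $E$. This proves Proposition 1. ∎

## 4. Analysis of the state equation near the critical point

Put $\mathbf u=(m^2,\lambda-\lambda_c)$.

**Proposition 2.** *For each $k\ge1$ there are vectors $\mathbf a,\mathbf a'$, independent of the state, such that for $\varepsilon\le\eta^{3k}$*
$$h/m=\mathbf a\cdot\mathbf u+O(\eta^k\varepsilon),\qquad E-E_c=\mathbf a'\cdot\mathbf u+O(\eta^k\varepsilon).$$

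**Expansion in walks.** Represent the field by bonds $x*$ to an extra spin $s_*=1$. For $e=xy$ put $s_e=s_xs_y$. Let $t_{xy}=\tanh(\lambda P(x-y))$ and $t_{x*}=\theta=\tanh h\le m$.

A subscript $A$ means that a finite set $A$ of bonds is deleted. Write $m_A(x)=\langle s_x\rangle_A$ and $g_A(x,v)=\langle s_xs_v\rangle_A$. Each such set comes with a list of *centres*: lattice sites such that every bond of $A$ contains one of them. Let $|A|$ be the length of the list, and put $\Psi(x,A)=\sum_z\Psi(x-z)$, summed over the list.

For $e\notin A$,
$$\langle F\rangle_A=\frac{\langle F\rangle_{A\cup e}+t_e\langle Fs_e\rangle_{A\cup e}}{1+t_e\langle s_e\rangle_{A\cup e}}.\tag{12}$$
Order the bonds at each site in a translation-invariant way, with $x*$ first. Let $A[xy]$ be $A$ together with the bonds at $x$ up to and including $xy$. This adds the centre $x$. Deleting these bonds successively gives, for $F$ independent of $s_x$,
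$$\langle s_xF\rangle_A=\sum_y\tau(x,y|A)\langle s_yF\rangle_{A[xy]},\qquad 
\tau(x,y|A)=t_{xy}\prod_{e\in A[xy]\setminus A}\frac1{1+t_e\langle s_e\rangle_{A[e]}}.\tag{13}$$
The sum includes $y=*$, and $\tau=0$ if $xy\in A$. In all later formulas $y$ is a lattice site unless stated otherwise.

For a walk $\omega$, let $A[\omega]$ be the accumulated deleted set and $\rho(\omega|A)$ the product of the successive $\tau$'s. In zero field with $\lambda\le\lambda_c$,
$$\sum_{\omega:x\to v,\ \text{first arrival}}\rho(\omega|A)=G_A^\lambda(x,v),\qquad \sum_{\omega:x\to v}\rho(\omega|A)\le2G^\lambda(x-v).\tag{14}$$
Iteration of (13) gives "$\le$" in the first formula. A return to $v$ has total weight at most $\lambda_c(P*G)(0)\le1/2$, which gives the second. The remainders of the iteration form a series bounded by $2G*G$, so they tend to zero. This gives equality in the first formula.

Denote the zero-field weights by $\tau^\lambda$, and the critical ones by $\tau^c$ and $\rho^c$. Lebowitz's inequality gives $0\le\partial_\lambda G_A^\lambda\le G*P*G\le K\eta$. It follows from (13) that
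$$\tfrac12\le\partial_\lambda\ln\tau^\lambda\le2\qquad(3/4\le\lambda<\lambda_c)\tag{15}$$
for every nonzero weight.

The critical weights are nearly local:
$$\begin{aligned}
|G_{A\cup B}(x,v)-G_B(x,v)|&\le\Psi(x,A),\\
|\tau^c(x,y|A\cup B)-\tau^c(x,y|B)|&\le P(x-y)[\Psi(x,A)+\Psi(y,A)],\\
\sum_{|\omega|=j}|\rho^c(\omega|A\cup B)-\rho^c(\omega|B)|&\le\Psi(x,A).
\end{aligned}\tag{16}$$
In the last line $j$ is fixed and $\omega$ starts at $x$. The first line follows from (12) and Lebowitz's inequality, one bond at a time. The second is trivial if $x$ or $y$ is a centre of $A$. Otherwise it follows from (13) and the first line, since a factor belonging to a bond $xz\in A$ differs from 1 by at most $2P(x-z)$. The third follows by telescoping.

**Comparison with the critical state.** Let $\varepsilon\le\eta^{3k}$, and put
$$\varepsilon'=\eta^{-k}\varepsilon,\qquad l=2k,\qquad \mu_A(x)=m_A(x)/m\in[0,1].$$
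Let $\tau',\rho',G'$ refer to zero field at $\lambda_c-\varepsilon'$. We claim that, for all $A$ and $B$,
$$|g_A-G_A|\le K\varepsilon,\qquad |\tau-\tau^c|\le K\varepsilon\tau^c,\qquad \theta\le K\varepsilon m,\tag{17}$$
$$0\le\mu_B(x)-\mu_{A\cup B}(x)\le\Psi(x,A)+K\varepsilon^2(|A|+|B|)^2,\tag{18}$$
$$|C_A(x,v)-G_A(x,v)|\le\varepsilon'\Psi(x-v)+K\varepsilon(\eta^k+\varepsilon|A|).\tag{19}$$

*An inequality for $C_A$.* In finite volume the switching lemma [10] gives $C_A(x,v)=\mathbf E\,G^{\lambda}_{\mathcal S}(x,v)$. Here $\mathcal S$ is the set of sites not connected to $*$ by two sourceless currents. The function $G^\lambda_{\mathcal S}$ is the zero-field correlation on $\mathcal S$ with $A$ deleted, and it vanishes unless $x,v\in\mathcal S$.

Split every bond of $\mathcal S$ into parallel bonds of strengths $(\lambda_c-\varepsilon)P$ and $(\lambda-\lambda_c+\varepsilon)P$. Iterate (13) until the walk reaches $v$ or uses a bond of the second kind. By Griffiths' inequalities, the earlier steps weigh no more than in the system with only bonds of the first kind. After the exceptional step, the remaining correlation is at most $G^\lambda_{\mathcal S}$. Using (14), averaging over $\mathcal S$ and passing to infinite volume, we obtain the entrywise matrix inequality
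$$C_A\le G_A+WC_A,\qquad W=4\varepsilon\,G^{\lambda_c-\varepsilon}*P,\qquad \sum_xW(x)\le K.\tag{20}$$

*Proof of (17).* We have $C_A\le g_A\le C+m^2$. By (5) and (6), $W*C\le K\varepsilon$. Thus (20) gives $g_A\le G_A+K\varepsilon$. Conversely, $g_A\ge G_A^{\lambda_c-\varepsilon}\ge G_A-K\varepsilon$. The bound on $\tau$ follows from (13) and $\theta m\le m^2$.

By (15), $\tau\ge\tau^{\lambda_c-K\varepsilon}\ge\tau'$. When a walk first visits a site, the step to $*$ has weight at least $\theta/2$. Iterating (13) and using (14) gives $m\ge\frac12\theta\chi(\lambda_c-K\varepsilon)$. Now (8) completes (17).

*Proof of (18).* By (12) and GHS, deleting bonds at a centre $z$ lowers $m_A(x)$ by at most
$$Km\Big[\bar C(x,z)+\sum_yP(z-y)\bar C(x,y)\Big],\tag{21}$$
where $\bar C$ bounds the covariances in the intermediate states. First take $\bar C=C+m^2$. This gives $W(m-m_A)\le Km\varepsilon|A|$. Moreover,
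$$C_A(z,z')\le C(z,z')+m(m-m_A(z))+m(m-m_A(z')),$$
and $W*C*W\le K\varepsilon^2$ by (5) and (6). Applying (20) on both sides yields
$$C_A\le G_A+WG+WC_AW\le G_A+\varepsilon\Psi+K\varepsilon^2(1+|A|).\tag{22}$$
Inserting this better bound into (21) proves (18).

*Proof of (19).* The upper bound is (22). For $x\ne v$, (13) gives
$$C_A(x,v)=\sum_y\tau\,C_{A[xy]}(y,v)-\sum_{y\text{ or }*}\tau\,m_{A[xy]}(y)\,[m_A(v)-m_{A[xy]}(v)],$$
where $\tau=\tau(x,y|A)$. Since $\sum_{y\text{ or }*}\tau\,m_{A[xy]}(y)=m_A(x)\le m$, (21) and (22) bound the second sum by $m^2[\Psi(x-v)+K\varepsilon^2(1+|A|)]$.

Replace $\tau$ by $\tau'$ in the first sum and iterate until the walk reaches $v$, where the covariance is at least $1-m^2$. By (8) and (14),
$$C_A(x,v)\ge(1-m^2)G'_A(x,v)-\varepsilon\Psi(x-v)-K\varepsilon^3\Big(\frac{|A|}{\varepsilon'}+\frac1{\varepsilon'^2}\Big).$$
Finally $G_A'\ge G_A-\varepsilon'\Psi$, which proves (19).

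**Loss of memory.** Call a sequence of $l$ steps a *block*. For a function $F$ of one block with $|F|\le1$, define
$$\mathcal TF(x,B)=\sum_\omega\rho^c(\omega|B)F(\text{last block of }\omega),$$
summed over walks of $2l+1$ blocks starting at $x$. Put
$$\pi(F)=\frac{\mathcal TF(x,\emptyset)}{\mathcal T1(x,\emptyset)},\qquad \varphi(x,B)=\frac{\mathcal T1(x,B)}{\mathcal T1(x,\emptyset)}.$$
These are independent of the state. We claim that, for $|B|\le r$ with $r$ fixed,
$$\mathcal TF(x,B)=\pi(F)\,\mathcal T1(x,B)+O(\eta^l).\tag{23}$$

Replace the weight of each block after the first by its weight $M(\omega_1,\omega_2)$ given only the preceding block. The discarded centres are separated from it by $l$ steps. By (16) and (7), the total error is $O(\eta^l)$.

Let $P(\omega)$ be the random-walk probability of $\omega$. Always $\rho^c\le KP(\omega)$. A random walk of bounded length is self-avoiding with probability $1-O(\eta)$. Such a walk has no forbidden step, and (13) and (7) give it weight $P(\omega)(1+O(\eta))$. Therefore $\mathcal T1(x,\emptyset)=1+O(\eta)$ and
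$$\sum_{\omega_1,\omega_2}P(\omega_1)\,|M(\omega_1,\omega_2)-P(\omega_2)|\le K\eta.$$
It follows that $M^2$ differs from the rank-one kernel $(M1)\otimes P$ by $O(\eta)$ as an operator on bounded functions.

The tensor square of a rank-one kernel annihilates antisymmetric functions. Hence $M^2\otimes M^2$ has norm $O(\eta)$ on bounded antisymmetric functions. Apply it $l$ times to $F(\omega)-F(\omega')$, and sum over the two first blocks with weights $\rho^c(\cdot|B)$ and $\rho^c(\cdot|\emptyset)$. This proves (23).

Now iterate (13) for $\mu_B(x)$ through $2l+1$ blocks. By (17), we may use critical weights and omit steps to $*$, with error $O(\varepsilon)$. By (18) and (7), the final factor $\mu$ may be replaced by a function $F$ of the last block, with error $O(\eta^l)$. Thus $\mu_B(x)=\pi(F)\mathcal T1(x,B)+O(\eta^l)$. Since $\mu_\emptyset=1$, another use of (18) gives
$$|\mu_{A\cup B}(x)-\varphi(x,B)|\le K\eta^{2k}+\Psi(x,A)+K\varepsilon^2|A|^2\qquad(|B|\le r).\tag{24}$$

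**Linear response of the weights.** Put $\Delta_A=g_A-G_A$ and
$$R_j(x,y,A)=K\eta^j+\Psi(x,A)+\Psi(y,A)+K\varepsilon|A|.$$
We claim that for every $j\le k$ and every fixed $r$ there are bounded, translation-covariant, state-independent vectors $\mathbf c,\mathbf d$ such that, for $|B|\le r$ and all $A$,
$$|\Delta_{A\cup B}(x,v)-\mathbf c(x,v,B)\cdot\mathbf u|\le\varepsilon R_j(x,v,A),\tag{25}$$
$$|(\tau-\tau^c)(x,y|A\cup B)-P(x-y)\,\mathbf d(x,y,B)\cdot\mathbf u|\le\varepsilon P(x-y)R_j(x,y,A).\tag{26}$$

For $j=0$ both follow from (17), with zero vectors.

At any order, (25) implies (26). To see this, linearize the product in (13) in $\lambda-\lambda_c$ and in the $\Delta$'s. The sum of the $t_e$ is bounded, and the field bond contributes $\theta m=O(\varepsilon^2)$. Substitute (25), and remove $A$ from the critical coefficients by (16).

It remains to deduce (25) at order $j+1$ from (26) at order $j$. We have $\Delta(v,v)=0$. For $x\ne v$ and $A'=A\cup B$, (13) and (17) give
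$$\Delta_{A'}(x,v)=\sum_y(\tau-\tau^c)\,G_{A'[xy]}(y,v)+\sum_y\tau^c\,\Delta_{A'[xy]}(y,v)+O(\varepsilon^2).$$
Iterate this $l$ times.

In the sums containing $\tau-\tau^c$, substitute (26), with $r+l$ in place of $r$. The error $K\eta^j\varepsilon$ is multiplied by $\sup P*G\le K\eta$, which gains one order.

In the terminal term write $\Delta=m^2\mu\mu+(C-G)$. After summation over the $l$ steps, the term $\varepsilon'\Psi$ in (19) contributes at most $K\varepsilon'\eta^l=K\eta^k\varepsilon$. Replace each $\mu$ by $\varphi$ using (24) and $\min(1,\varepsilon^2|A|^2)\le\varepsilon|A|$.

Finally remove $A$ from the critical coefficients by (16). What remains is linear in $\mathbf u$, with bounded state-independent coefficients, and all errors are bounded by $\varepsilon R_{j+1}$. This completes the induction.

Taking $A=B=\emptyset$ in (25) proves the assertion about $E$ in Proposition 2.

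**The state equation.** Define a probability on walks from the origin by $\nu(\omega)=\rho'(\omega|\emptyset)/X$. By (8) and (14), the normalization satisfies $1\le\varepsilon'X\le4$.

Let $x$ be the endpoint of $\omega$. Write $\emptyset[\omega]=A\cup B$, where $B$ comes from the last $l$ steps. Cutting the walk at the relevant centres and using (14) and (7) gives
$$\nu(\Psi(x,A))\le K\eta^{2k},\qquad \nu(|A|^2)\le K\varepsilon'^{-2}.\tag{27}$$
Walks of bounded length have probability $O(\varepsilon')$.

Let $F$ be a bounded function of the last block. Cut off the last $2l+1$ blocks and use (15), (16), (23) and (27). This gives $\nu(F)=\pi(F)\,\nu(\mathcal T1(x,B))+O(\eta^{2k})$. The choice $F=1$ fixes the normalization, so
$$\nu(F)=\pi(F)+O(\eta^{2k}).\tag{28}$$

Write (13) for $\mu$ with $\tau=\tau'+(\tau-\tau')$, and iterate the $\tau'$ part. We obtain the exact identity
$$\frac1X=\nu\Big(\frac{\tau(x,*)}m+\sum_y(\tau-\tau')(x,y)\,\mu(y)\Big).\tag{29}$$
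Here the weights are taken with $\emptyset[\omega]$ deleted, and $\mu(y)$ with $\emptyset[\omega][xy]$ deleted.

Identity (29) holds, with the same $\nu$, for any second state. Choose one whose parameter $\tilde\varepsilon$ tends to zero, by taking the field to zero just below $\lambda_c$. Estimates (17) and (24) apply to it as well. Subtraction gives
$$\nu\Big(\frac{\tau(x,*)}m+\sum_y(\tau-\tau^c)\mu\Big)=\nu\Big(\sum_y(\tau^c-\tau')(\tilde\mu-\mu)\Big)+O(\tilde\varepsilon).$$
By (15), (24) and (27), the first term on the right is at most $K\varepsilon'(\eta^{2k}+\varepsilon^2/\varepsilon'^2)=O(\eta^k\varepsilon)$ in modulus.

On the left, $\tau(x,*)/m$ equals $h/m+O(\varepsilon^2)$ if $x$ has not been visited earlier, and zero otherwise. Let $F_0$ indicate that there is no earlier visit within the last block. Using $F_0$ instead costs at most $\varepsilon\Psi(x,A)$. In the other term use (24) and (26), and put
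$$\mathbf F=\sum_yP(x-y)\,\mathbf d(x,y,B)\,\varphi(y,B[xy]).$$
By (27) and (28),
$$\frac hm\,\pi(F_0)+\pi(\mathbf F)\cdot\mathbf u=O(\eta^k\varepsilon).$$
Since $\pi(F_0)=1+O(\eta)$, Proposition 2 follows. ∎

**Proof of the theorem.** Take $k=n+2$, $U=U_{7k+1}$ and $\bar E=E_{7k+1}$. By (9), it suffices to prove (1)–(3) for these functions with $\eta^k$ in place of $\delta$. We first show that
$$|h/m-U|\le K\eta^{4k}\qquad\text{if }\varepsilon\ge\eta^{4k}.\tag{30}$$
For $m\ge\eta^{3k}$ this is Proposition 1.

For smaller $m$, (8) forces $\lambda<\lambda_c$ and $\chi\le4\eta^{-4k}$. GHS gives $m\le h\chi$ and $g_A\le G_A^\lambda+m^2$. Hence $\tau\ge(1-Km^2)\tau^\lambda$, and (13), (14) give $m/\theta\ge\chi-Km^2\chi^2$. Therefore
$$1/\chi\le h/m\le1/\chi+Km^2\qquad(m\le\eta^{3k}).$$
Comparison with the state having the same $\lambda$ and $m=\eta^{3k}$ proves (30).

Take $\lambda=\lambda_c-\eta^{4k}$ and $h\downarrow0$. Then (30) and (8) give $U(0,\lambda_c)=O(\eta^{4k})$, which proves (1). Proposition 1 also gives $E_c=\bar E(0,\lambda_c)+O(\eta^{7k})$. Thus (2) and (3) hold for $\varepsilon\ge\eta^{3k}$.

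Next take $\lambda=\lambda_c-\eta^{3k}/2$, first with $m\downarrow0$ and then with $m^2=\eta^{3k}/2$. Both Proposition 2 and the additive estimates apply to these states. They show that
$$\mathbf a=\nabla U(0,\lambda_c)+O(\eta^k),\qquad \mathbf a'=\nabla\bar E(0,\lambda_c)+O(\eta^k).$$
Proposition 2 now gives (2) and (3) for $\varepsilon\le\eta^{3k}$. The case $h=0$ follows by a limit.

Finally put $V(z)=U_n(z^2,\lambda)-U_n(0,\lambda_c)-h/z$. By (9), $zV'(z)\ge z^2/2+h/z$, and $V(z)\to\infty$ as $z\uparrow1$. By (8) and $m\le h\chi$, we have $m^2+h/m\ge c\varepsilon$. Hence $zV'(z)\ge c\varepsilon$ for $z\in[m/2,2m]\cap(0,1)$. Since $|V(m)|\le K\delta\varepsilon$ by (2), $V$ has a unique zero and (4) holds. ∎

## 5. Discussion and conclusions

For the isotropic hypercubic lattice the known coefficients [6] give
$$f_4=f_2-\frac{\lambda^3}{3\gamma^2}m^2(1-m^2)^2-\frac{\lambda^4}{8\gamma^2}(1-m^2)^4+O(\gamma^{-3}).$$
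Let $\vartheta=|\lambda/\lambda_c-1|$. Define the jump of the specific heat by the zero-field difference quotient
$$\Delta=\frac{\lambda_c}{2\vartheta}\big[E(\lambda_c(1+\vartheta))+E(\lambda_c(1-\vartheta))-2E_c\big].$$
Put $a=-\lambda\partial_\lambda U_n$ and $a'=\partial_{m^2}U_n$, evaluated at $(0,\lambda_c)$. By (2) and (3), up to errors $O(\delta+\varepsilon)$,
$$\vartheta\chi=1/a,\qquad m^2/\vartheta=a/a',\qquad h/m^3=a',\qquad \Delta=a^2/2a'.$$
These refer respectively to the disordered phase, the ordered phase, the critical isotherm and the two phases together. Table 1 shows the case $n=4$. Larger $n$ gives any further order.

**Table 1.** Critical data for $\gamma=2D$, up to $O(\gamma^{-3})$. The last four rows hold for all $0<\varepsilon\le\gamma^{-3}$.

| Quantity | Gaussian approximation [1] | Theorem |
|---|---|---|
| $\gamma b_c$ | $1+\gamma^{-1}+2\gamma^{-2}$ | $1+\gamma^{-1}+\frac73\gamma^{-2}$ |
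| $\vartheta\chi$ | $1+\gamma^{-1}+3\gamma^{-2}$ | $1+\gamma^{-1}+\frac{14}3\gamma^{-2}$ |
| $m^2/3\vartheta$ | $1+2\gamma^{-1}+10\gamma^{-2}$ | $1+2\gamma^{-1}+\frac{28}3\gamma^{-2}$ |
| $3h/m^3$ | $1-3\gamma^{-1}-6\gamma^{-2}$ | $1-3\gamma^{-1}-7\gamma^{-2}$ |
| $2\Delta/3$ | $1+\gamma^{-1}+6\gamma^{-2}$ | $1+\gamma^{-1}+\frac{11}3\gamma^{-2}$ |

The first row agrees with the series of [7], [8]. The Gaussian approximation gives the first correction to mean-field theory correctly in every row, and the second incorrectly in every row.

For anisotropic nearest-neighbour couplings, $f_3-f_2=-\frac13\lambda^3m^2(1-m^2)^2\sum_xP(x)^3$. Hence (1) gives
$$\gamma b_c=1+\gamma^{-1}-\tfrac23\sum_xP(x)^3+O(\gamma^{-2}).$$
The effective coordination number alone thus determines the critical point only up to terms of order $\gamma^{-3/2}$.

The theorem is asymptotic, and we have not evaluated $K$ or $\gamma_0$. It applies in three dimensions to the long-range family (b) with small $\alpha$, but gives no bound for the nearest-neighbour cubic lattice, where $\gamma=6$. For that lattice, rigorous numerical bounds on $b_c$ are given in [21].

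**References**

[1] Kryzhanovsky B, Litinskii L 2016 $n$-vicinities method for three dimensional Ising model, arXiv:1606.09034

[2] Kryzhanovsky B, Litinskii L 2017 *Physica* A **468** 493

[3] Litinskii L, Kryzhanovsky B 2018 *Physica* A **510** 702

[4] $n$-vicinity method for Ising model with long-range interaction 2020, arXiv:2012.06787

[5] Plefka T 1982 *J. Phys.* A **15** 1971

[6] Georges A, Yedidia J S 1991 *J. Phys.* A **24** 2173

[7] Fisher M E, Gaunt D S 1964 *Phys. Rev.* **133** A224

[8] Butera P, Pernici M 2012 *Phys. Rev.* E **86** 011139

[9] Biskup M, Chayes L, Crawford N 2006 *J. Stat. Phys.* **122** 1139

[10] Aizenman M 1982 *Commun. Math. Phys.* **86** 1

[11] Aizenman M, Fernández R 1986 *J. Stat. Phys.* **44** 393

[12] Panis R 2024 The incipient infinite cluster of the FK-Ising model in dimensions $d\ge3$ and the susceptibility of the high-dimensional Ising model, arXiv:2406.15243

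[13] Duminil-Copin H, Markar A, Panis R, Slade G 2026 A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438

[14] Callen H B 1963 *Phys. Lett.* **4** 161

[15] Hara T, Slade G 1995 *Combin. Probab. Comput.* **4** 197

[16] Fernández R, Fröhlich J, Sokal A D 1992 *Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory* (Berlin: Springer)

[17] Simon B 1993 *The Statistical Mechanics of Lattice Gases* vol 1 (Princeton: Princeton University Press)

[18] Lebowitz J L 1972 *Commun. Math. Phys.* **28** 313

[19] Fröhlich J, Israel R, Lieb E H, Simon B 1978 *Commun. Math. Phys.* **62** 1

[20] Duminil-Copin H, Tassion V 2016 *Commun. Math. Phys.* **343** 725

[21] Qiu Z 2026 Upper and lower bounds for the critical point of the three-dimensional Ising model, arXiv:2611.31872
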